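\documentclass{article}
\usepackage{amsmath,amssymb,amsthm}
\usepackage{natbib}
\usepackage[margin=1.1in]{geometry}

\theoremstyle{plain}
\newtheorem{prop}{Proposition}
\newtheorem{coro}[prop]{Corollary}
\newtheorem{lemm}[prop]{Lemma}
\newtheorem{theo}[prop]{Theorem}
\theoremstyle{definition}
\newtheorem{assu}{Assumption}

\newcommand{\E}{\mathbb{E}}
\newcommand{\PP}{\mathbb{P}}
\newcommand{\RR}{\mathbb{R}}
\newcommand{\nn}{\mathcal{N}}
\newcommand{\muc}{\mu_{\rm c}}
\newcommand{\hmuc}{\hat\mu_{\rm c}}
\newcommand{\nt}{n_{\rm t}}
\newcommand{\hb}{\hat\beta}
\newcommand{\htau}{\hat\tau}
\newcommand{\bG}{\mathbf{G}}
\newcommand{\Var}{\operatorname{Var}}

\begin{document}

\title{The Computational Price of an Unknown Propensity Score:\\ Limits of De-Biased Inference Beyond Linear Models}
\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

\begin{abstract}
When the outcome regression in an unconfounded study is sparse and linear, and can be learned with error $\rho$, residual balancing estimates the average treatment effect with error $n^{-1/2}+\rho^2$ under overlap alone. Recent work shows that this rate is statistically attainable for general outcome models. We prove that it is not in general attainable in polynomial time, unless worst-case lattice problems have efficient quantum algorithms. We study sparse generalized linear models with a known link of H\"older smoothness $\alpha\in[1,2]$, where a convex program learns the regression at the usual rate $\rho=\sqrt{k\log(p)/n}$. If the propensity score is known to within $\delta$, the minimax error is $n^{-1/2}+\rho\min(\rho,\delta)$. Among polynomial-time estimators it is $n^{-1/2}+\rho\min(\rho,\delta)+\delta\rho^\alpha$, up to an arbitrarily small power of $n$. For Lipschitz links, the product rate of doubly robust estimation is therefore statistically suboptimal but computationally optimal. The lower bound holds with independent Gaussian covariates. With stratified Gaussian covariates, it holds for every fixed link that has a kink.
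\end{abstract}

\section{Introduction}

Two unknown functions stand between an unconfounded observational study and its average treatment effect: the outcome regression and the propensity score. If they are estimated with errors $\rho$ and $\delta$, doubly robust methods recover the effect with error of order $n^{-1/2}+\delta\rho$ \citep{RRZ,Farrell,DML}. When little is known about treatment assignment, $\delta$ is of order one, and this guarantee is no better than that of the regression alone.

\citet{AIW} showed that the propensity score can be dispensed with if the outcome model is sparse and linear. They re-weight lasso residuals so as to approximately balance the covariates, and obtain error $n^{-1/2}+\rho^2$ assuming only overlap. They attributed the gain to linearity, and ended by asking what happens in generalized linear models. Later work suggests that linearity is incidental. \citet{HW21} extended balancing to convex function classes. \citet{GYCF} obtained the rate $n^{-1/2}+\rho^2$ for general well-specified classes, and \citet{Gu} and \citet{HS} found sharp rates when a treatment model is also available. The product rate thus appears to be a removable feature of doubly robust methods. These general results, however, call for maximizing an imbalance over the whole outcome model, which is typically a non-convex problem. They leave open whether a regression that can be \emph{fit} efficiently can also be \emph{de-biased} efficiently.

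We show that the answer is no, and we determine the size of the loss in the models that \citet{AIW} asked about. Let the control regression be $\psi(x\cdot\beta)$, where $\beta\in\RR^p$ is $k$-sparse and $\psi$ is a known increasing link of H\"older smoothness $\alpha\in[1,2]$. A convex program learns this regression at the rate $\rho=\sqrt{k\log(p)/n}$ for every $\alpha$. If the propensity score is known to within $\delta$, the best rates for the average effect on the treated are
\begin{align}
\label{eq:stat}
r_n^{\rm stat}&=n^{-1/2}+\rho\min(\rho,\delta) &&\text{with unlimited computation,}\\
\label{eq:poly}
r_n^{\rm poly}&=n^{-1/2}+\rho\min(\rho,\delta)+\delta\rho^{\alpha} &&\text{in polynomial time.}
\end{align}
Our main result is that the last term in \eqref{eq:poly} cannot be reduced by any power of $n$. It applies to all polynomial-time estimators. Its one unproved hypothesis is the worst-case hardness of lattice problems that underlies lattice-based cryptography \citep{Regev}.

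Under overlap alone, $\sqrt n$-consistency is therefore statistically possible up to $k\approx n^{1/2}$, but computationally possible only up to $k\approx n^{1-1/\alpha}$. At $\alpha=2$ the two thresholds agree. At $\alpha=1$, no efficient method improves on the exponent of the plug-in estimator, and with a propensity estimate no efficient method improves on that of the doubly robust estimator. For every $\alpha$, the best efficient strategy is to linearize the model and balance the linear term.

The reason is that a confounder can be observed and yet be infeasible to compute. In our construction, treatment and outcome both depend on the phase of $x\cdot\beta$ modulo a period slightly shorter than $\rho$. A regression estimate of $\beta$ is too coarse to reveal this phase, and refining it amounts to solving a lattice problem. To an efficient analyst, the phase is then indistinguishable from an unmeasured confounder. We obtain a study with Gaussian covariates, overlap, a correctly specified outcome model and no treatment effect, which looks like a randomized trial with an effect of nearly $\sqrt k$ standard errors.

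This first construction uses a link with small, rapid oscillations. A second theorem shows that oscillation is not the source of the difficulty. When Gaussian covariates are interacted with a categorical variable, the same lower bound holds for every fixed link with a single kink or cusp, such as the leaky rectifier.

Section \ref{sec:main} describes the model and two balancing estimators, one efficient and one not. Section \ref{sec:theory} gives their rates and the matching lower bounds, and Section \ref{sec:disc} discusses the scope of the results. Proofs are collected in the appendix.

\section{Estimating Average Treatment Effects in Generalized Linear Models}
\label{sec:main}

\subsection{Setting and Notation}

We observe $n$ independent copies of $(X,W,Y)$, where $X\in\RR^p$ holds the covariates, $W\in\{0,1\}$ is the treatment, and $Y=Y(W)$ is one of two potential outcomes. Write $e(x)=\PP[W=1\mid X=x]$, $\muc(x)=\E[Y(0)\mid X=x]$ and $\tau(x)=\E[Y(1)-Y(0)\mid X=x]$. The target is the average effect on the treated,
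\[
\tau=\E[\tau(X)\mid W=1].
\]
We divide the sample into two halves, and write $\E_1$ and $\E_2$ for the averages over them.

\begin{assu}[Unconfoundedness and Noise]
\label{a:unconf}
Given $X$, the treatment is independent of the potential outcomes. Given $(X,W)$, the noise $\varepsilon=Y-\E[Y\mid X,W]$ is sub-Gaussian with parameter $\sigma^2$ and has variance at least $\sigma^{-2}$. Moreover, $\E[\tau(X)^2]\le\sigma^2$.
\end{assu}

\begin{assu}[Generalized Linearity]
\label{a:glm}
We have $\muc(x)=\psi(x\cdot\beta)$ with $\|\beta\|_0\le k$. The link $\psi$ is known, and is an integral of a function $\psi'$ with $0\le\psi'\le L$ and $|\psi'(t)-\psi'(t')|\le L|t-t'|^{\alpha-1}$ for $t\ne t'$. Here $\alpha\in[1,2]$.
\end{assu}

The case $\alpha=1$ covers all non-decreasing Lipschitz links. The identity, logistic and probit links have $\alpha=2$.

\begin{assu}[Overlap]
\label{a:overlap}
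There are known functions $e_-$ and $e_+$ with $\eta\le e_-\le e\le e_+\le1-\eta$ and $e_+-e_-\le\delta$.
\end{assu}

The choice $e_-=\eta$, $e_+=1-\eta$ is overlap and nothing more. Smaller values of $\delta$ describe an analyst who has a propensity estimate of that accuracy.

\begin{assu}[Design]
\label{a:design}
For all $v$, $\E[(X\cdot v)^2]\le\nu\|v\|_2^2$. With probability at least $1-1/n$, we have $\E_h[X_j^2]\le\nu$ for $h=1,2$ and every coordinate $j$, and
\[
M(v):=\E_1\big[(1-W)\{\psi(X\cdot(\beta+v))-\psi(X\cdot\beta)\}\,X\cdot v\big]\ge\omega\|v\|_2^2
\]
for all $v$ with $\|v\|_2\le1$ and $\|v\|_1\le4\sqrt k\|v\|_2$.
\end{assu}

The last condition is restricted strong convexity \citep{NRWY}. When $\psi'$ is bounded away from zero, it is the usual restricted eigenvalue condition on the controls. The positive constants $\sigma,L,\eta,\nu,\omega$ are fixed and known. We let $p\to\infty$ and $\rho=\sqrt{k\log(p)/n}\to0$, and all $O_P$ statements are uniform over the model.

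\subsection{Residual Balancing with a Link Function}

A residual balancing estimator starts from a fit $\hmuc(x)=\psi(x\cdot\hb)$, and compares the treated residuals with weighted control residuals. Given weights $\gamma_i$ for the second half of the sample, put $Z_i=W_i-(1-W_i)\gamma_i$. The weights should make $Z$ nearly orthogonal to the regression error $\muc-\hmuc$. One can ask this of the linearized error or of the error itself, which gives two measures of imbalance:
\begin{align*}
I_{\rm lin}(\gamma)&=\big\|\E_2[Z\,\psi'(X\cdot\hb)\,X]\big\|_\infty,\\
I_{\rm ex}(\gamma)&=\sup\Big\{\big|\E_2[Z\{\psi(X\cdot b)-\psi(X\cdot\hb)\}]\big|\ :\ \|b-\hb\|_1\le6\lambda k/\omega\Big\}.
\end{align*}
Here $\lambda=8\sigma\sqrt{\nu\log(p)/n}$. The first measure is the one proposed, without analysis, in the discussion of \citet{AIW}.

\begin{center}
\fbox{\parbox{0.94\textwidth}{
\textbf{Procedure 1.} \textsc{Linearized and Exact Residual Balancing}
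\begin{enumerate}
\item With $\Psi$ an antiderivative of $\psi$, let $\hb$ minimize the convex function
\[
\E_1\big[(1-W)\{\Psi(X\cdot b)-Y\,X\cdot b\}\big]+\lambda\|b\|_1 .
\]
Set $\hb=0$ if there is no minimizer.
\item Minimize $I_{\rm lin}(\gamma)$ (\emph{linearized balancing}) or $I_{\rm ex}(\gamma)$ (\emph{exact balancing}) subject to
\[
\frac{e_-(X_i)}{1-e_-(X_i)}\le\gamma_i\le\frac{e_+(X_i)}{1-e_+(X_i)}.
\]
\item Report $\htau=\E_2[Z\{Y-\hmuc(X)\}]\,/\,\E_2[W]$.
\end{enumerate}}}
\end{center}

Let $\nt$ be the number of treated units in the second half, and let $\bar\tau$ be the average of $\tau(X_i)$ over them. Write $R(x)=\muc(x)-\hmuc(x)-\psi'(x\cdot\hb)\,x\cdot(\beta-\hb)$ for the linearization remainder.

\begin{prop}
\label{p:main}
For any weights, $\E_2[W]\,(\htau-\bar\tau)=\E_2[Z\varepsilon]+B$, where $B=\E_2[Z(\muc-\hmuc)(X)]$ satisfies
\[
|B|\le I_{\rm lin}(\gamma)\,\|\hb-\beta\|_1+\big|\E_2[ZR(X)]\big| .
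\]
If $\|\hb-\beta\|_1\le6\lambda k/\omega$, then also $|B|\le I_{\rm ex}(\gamma)$.
\end{prop}

Linearized balancing is a linear program, but it leaves $R$ uncorrected. Exact balancing corrects for $R$, but evaluating $I_{\rm ex}$ is a non-convex maximization. The question is whether some other efficient method can remove the contribution of $R$.

\subsection{Related Work}

Approximate balancing weights are due to \citet{Zub}. For smooth links, balancing derivative-weighted covariates has been analyzed by \citet{HW20} and \citet{Kong}, so the case $\alpha=2$ of our upper bound is not new in substance. Exact balancing is an instance of the approach of \citet{HW21} and \citet{GYCF}. The rate \eqref{eq:stat} has the same form as those of \citet{Gu} and \citet{HS}, and its lower bound follows an argument of \citet{CG}. We include short proofs of these facts so that both rates refer to one model. Other ways of weakening the product condition use further sparse structure \citep{BWZ,LWW} or regularity of the fitted nuisance functions \citep{BKDB,LLC}.

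\citet{BKW} and \citet{JS} show that first-order de-biasing is optimal when each nuisance function is known only to lie in a ball around a pilot estimate. Such balls are far larger than the model used to fit the pilot, and the improvements of \citet{GYCF} come from exploiting this difference. We show that, for efficient estimators, the product rate can be binding inside a correctly specified model with $k$ parameters.

Computational lower bounds in statistics usually concern problems where the signal is itself hard to find \citep{BR,ZWJ}. \citet{XH} study such barriers for testing linear functionals with general loadings in sparse linear regression. In our problem the regression is easy to learn, and only the de-biasing step is hard. Our reductions start from the continuous learning with errors problem of \citet{BRST}, which has been used to show that periodic neurons are hard to learn \citep{SZB} and that halfspaces and rectifiers are hard to learn agnostically \citep{DKR,Tiegel}. Those results do not apply directly here, because our analyst also sees well-specified outcomes that carry information about the hidden direction. Accounting for this information is the main task in both reductions. We know of no earlier lower bound for treatment effects based on a worst-case hardness assumption.

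Finally, the threshold $n^{1-1/\alpha}$ is familiar from the estimation of $\alpha$-smooth functionals of a Gaussian mean \citep{INK,KZ}. There it is an information-theoretic limit. Here overlap removes it statistically, and it returns as a computational limit.

\section{Statistical and Computational Rates}
\label{sec:theory}

\subsection{What Balancing Achieves}

We first record that the smoothness of the link plays no role in learning the regression.

\begin{lemm}
\label{l:pilot}
Under Assumptions \ref{a:unconf}--\ref{a:design}, with probability tending to one, $\|\hb-\beta\|_2\le3\lambda\sqrt k/(2\omega)$ and $\|\hb-\beta\|_1\le6\lambda k/\omega$. In particular, $\hmuc$ has root-mean-squared error $O_P(\rho)$.
\end{lemm}

\begin{theo}
\label{t:upper}
Under Assumptions \ref{a:unconf}--\ref{a:design}, we have $\htau-\tau=O_P(n^{-1/2}+b_n)$, where
\[
b_n=\begin{cases}\rho\min(\rho,\delta)+\delta\rho^\alpha&\text{for linearized balancing,}\\ \rho\min(\rho,\delta)&\text{for exact balancing.}\end{cases}
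\]
If $b_n=o(n^{-1/2})$, then $(\htau-\bar\tau)/\sqrt V\Rightarrow\nn(0,1)$, where $V=\nt^{-2}\sum_iZ_i^2\Var[\varepsilon_i\mid X_i,W_i]$ is of order $1/n$ and the sum runs over the second half. The estimate
\[
\hat V=\nt^{-2}\sum_iZ_i^2\{Y_i-\hmuc(X_i)-\htau W_i\}^2
\]
satisfies $\hat V/V\ge1-o_P(1)$, and $\hat V/V\to_p1$ if $\tau(x)$ is constant.
\end{theo}

\subsection{A Confounder that Cannot Be Computed}

We now turn to lower bounds. A \emph{polynomial-time estimator} is a randomized algorithm that runs in time polynomial in $n$, reads the sample, and may evaluate $\psi$, $\psi'$ and $e_\pm$.\footnote{We follow the usual convention of writing algorithms in terms of real numbers. They are implemented with polynomially many bits, and with convex programs and one-dimensional integrals evaluated to a sufficiently small inverse-polynomial error.}

Fix a constant $A>0$. In the \emph{continuous learning with errors} problem in dimension $d$, one receives independent pairs $(G_i,\Theta_i)$ with $G_i\sim\nn(0,I_d)$, and must decide between two cases. In the \emph{uniform} case, $\Theta_i$ is uniform on $[0,2\pi)$ and independent of $G_i$. In the \emph{planted} case,
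\begin{equation}
\label{eq:clwe}
\Theta_i=6\sqrt d\;G_i\cdot w+d^{-A}\xi_i\pmod{2\pi},
\end{equation}
where $w$ is a uniformly random unit vector shared by all pairs and the $\xi_i$ are independent standard normals. The advantage of an algorithm is the difference between its acceptance probabilities in the two cases.

\begin{assu}[Lattice Hardness]
\label{a:lattice}
There are no constants $A,A'>0$ for which a randomized algorithm, running in time polynomial in $d$, has advantage at least $d^{-A'}$ for all large $d$.
\end{assu}

\citet{BRST} prove that such an algorithm would give a polynomial-time quantum algorithm that approximates the length of the shortest nonzero vector, in \emph{every} $d$-dimensional lattice, to within a polynomial factor.\footnote{Their result requires a frequency parameter of at least $2\sqrt d$, a noise parameter in $(0,1)$, and a polynomially bounded ratio of the two. In their normalization, \eqref{eq:clwe} has frequency $6\sqrt{d/(2\pi)}$ and noise $d^{-A}/\sqrt{2\pi}$. \citet{GVV} give related classical reductions from the ordinary learning with errors problem.} Assumption \ref{a:lattice} thus follows from the standard hypothesis of lattice-based cryptography.

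For the rest of the paper, fix rational numbers $0<\kappa<1$, $\kappa'\ge\kappa$ and $\iota\ge0$, and set
\[
k=\lfloor n^\kappa\rfloor,\qquad p=\lceil n^{\kappa'}\rceil,\qquad\delta=n^{-\iota}/2,\qquad e_\pm=(1\pm\delta)/2,\qquad\eta=1/4 .
\]
The case $\iota=0$ is overlap alone. Let $\mathcal P_n(\alpha)$ consist of all links and distributions that satisfy Assumptions \ref{a:unconf}--\ref{a:design}, where $\sigma,L,\nu$ and $1/\omega$ are sufficiently large constants. The link is always disclosed to the estimator.

\begin{theo}
\label{t:gauss}
Suppose that Assumption \ref{a:lattice} holds. For every $\alpha\in[1,2]$, every $\upsilon>0$ and every polynomial-time estimator $\htau$,
\begin{equation}
\label{eq:lower}
\limsup_{n\to\infty}\ \sup_{\mathcal P_n(\alpha)}\ \PP\Big[\,|\htau-\tau|\ge n^{-\upsilon}\,\delta\,(k/n)^{\alpha/2}\Big]\ge\frac12 .
\end{equation}
This remains true if the covariates are an intercept and $p-1$ independent standard normals, the treatment effect is constant, and $\beta$ is known to be supported on the first $k$ coordinates.
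\end{theo}

Since the relevant covariates are known and the design is isotropic, the difficulty comes neither from variable selection nor from collinearity. Nor does it require a weak signal: the proof allows the slopes to be centered at any given vector.

The proof uses the link $\psi(t)=t+a\sin(\Gamma t)$, with $\Gamma$ slightly larger than $\sqrt{n/k}$ and $a=\Gamma^{-\alpha}/2$. We would like the secret in \eqref{eq:clwe} to play the role of $\Gamma\beta$. The obstacle is that the reduction must then simulate $X_i\cdot\beta+\varepsilon_i$ without knowing $\beta$. We draw these outcomes first, and hide the secret in the posterior uncertainty about $\beta$. Gaussian decompositions of this kind are used in cryptography to handle leakage about a secret \citep{BD,KLSS}. We then add a second, truly random phase to the outcome noise. If treatment depends on the phase of $X\cdot\beta$, the data have no treatment effect. If it depends on the random phase, the data have the law of a randomized trial with effect $a\delta$. No efficient algorithm can tell which phase was used.

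The lower bound applies all the more when the link is unknown, as in the monotone single-index model $\muc(x)=g(x\cdot s)$ with $\|s\|_2=1$. In that model, smoothness does not help if weak signals are allowed. Indeed, with $\alpha=1$ and slopes centered at zero, our construction has $\|g^{(j)}\|_\infty=O_P(\sqrt{k/n}\,d^{(j-1)/2})$ for $j\ge1$, where $d$ is an arbitrarily small power of $n$.

\subsection{Every Link with a Kink}

The link in Theorem \ref{t:gauss} depends on $n$, and one may ask whether the gap exists for links that are used in practice. For $1\le\alpha<2$, say that $\psi$ has a \emph{singularity of order $\alpha$} if
\begin{equation}
\label{eq:sing}
\psi(t)=c_1t+c_2t_+^\alpha+O(t^2)\quad\text{as }t\to0,
\end{equation}
where $c_2\ne0$, and $c_1>0$ if $\alpha>1$. Placing the singularity at the origin is a normalization. A singularity of order one is a kink, as in the rectifier $t_+$ or the leaky rectifier $\max(t,t/2)$.

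The \emph{stratified design} with $J$ strata and $q$ covariates is
\[
X=\sqrt J\;\mathbf e_S\otimes(1,G),\qquad S\text{ uniform on }\{1,\dots,J\},\qquad G\sim\nn(0,I_q),
\]
where $S$ and $G$ are independent and $\mathbf e_S$ is a standard basis vector. It describes a study across $J$ sites, each with its own intercept and slopes. The scaling gives $\E[XX^\top]=I$.

\begin{theo}
\label{t:kink}
Suppose that Assumption \ref{a:lattice} holds. Let $\psi$ be a fixed, polynomial-time computable link that satisfies Assumption \ref{a:glm} and has a singularity of order $\alpha\in[1,2)$. For every $\upsilon>0$, there are stratified designs of dimension $J(q+1)\le k$ such that \eqref{eq:lower} holds for every polynomial-time estimator, with the supremum taken over distributions that have this link and this design and satisfy Assumptions \ref{a:unconf}--\ref{a:overlap}. If $\psi'$ is bounded away from zero, these distributions also satisfy Assumption \ref{a:design}.
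\end{theo}

For example, take the leaky rectifier, $k=n^{0.49}$ coefficients, and overlap alone. Exact balancing is $\sqrt n$-consistent and asymptotically normal. No polynomial-time estimator converges uniformly at the rate $n^{-0.256}$.

The proof differs from that of Theorem \ref{t:gauss}, because a kink cannot be simulated from a phase. Each stratum gets its own hidden direction, and the slopes are small enough that the outcomes carry a bounded amount of information about it. The squaring argument of \citet{DY} shows that the propensity score stays hidden in spite of this information. We then use the Fourier tail of the singularity to choose a periodic propensity score whose confounding imitates a change of intercept, to high order in the Hermite expansion. This step is moment matching in the spirit of \citet{LNS} and \citet{DKS}. Within one stratum the bias is smaller than the standard error, but it has the same sign in all strata and so does not average out.

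\subsection{The Two Minimax Rates}

The remaining terms in \eqref{eq:poly} are statistical, and require no hardness assumption.

\begin{prop}
\label{p:stat}
If $\kappa'>2\kappa$, there is a $c>0$ such that every estimator satisfies
\[
\liminf_{n\to\infty}\ \sup_{\mathcal P_n(\alpha)}\PP\big[\,|\htau-\tau|\ge c\,r_n^{\rm stat}\big]\ge1/4 .
\]
\end{prop}

Call a rate $r_n$ attainable if some estimator has $\htau-\tau=O_P(r_n)$ uniformly over $\mathcal P_n(\alpha)$.

\begin{coro}
\label{c:rates}
Let $\alpha\in[1,2]$ and $\kappa'>2\kappa$. The rate $r_n^{\rm stat}$ is attainable, and no rate of smaller order is. The rate $r_n^{\rm poly}$ is attainable in polynomial time. Under Assumption \ref{a:lattice}, $n^{-\upsilon}r_n^{\rm poly}$ is not attainable in polynomial time for any $\upsilon>0$.
\end{coro}

At $\alpha=1$, the rate $r_n^{\rm poly}$ is of order $n^{-1/2}+\delta\rho$. The condition $\delta\rho=O(n^{-1/2})$ of double machine learning is thus necessary for polynomial-time $\sqrt n$-consistency, up to an arbitrarily small power of $n$. Statistically, $\rho=O(n^{-1/4})$ suffices whatever the value of $\delta$.

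\section{Discussion}
\label{sec:disc}

Overlap guarantees that good balancing weights exist, since the true treatment odds are such weights. In a linear model, that is enough for a convex program to find good weights. Beyond linear models the weights still exist, but our results show that no efficient procedure can in general reproduce their benefit. Linearity therefore matters for residual balancing, although the reason is computational. A propensity model can be indispensable even when it is not needed for the statistical rate.

The lower bounds have limits. They are conditional on Assumption \ref{a:lattice}, and they determine exponents but not logarithmic factors. They give no gap for smooth known links such as the logistic. They also use propensity scores that oscillate along an unknown direction. An analyst may reasonably rule these out, but doing so is an assumption about treatment assignment that goes beyond overlap.

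Two questions remain. The first is whether Theorem \ref{t:kink} holds for unstratified Gaussian covariates. There the outcomes carry far more information about a single hidden direction than the squaring argument can absorb. The second is to characterize the outcome models that can be de-biased efficiently. For generalized linear models, the quantity that decides the matter is the error of linearization at the scale of the estimation error. It would be useful to know how widely this holds.

{\small
\begin{thebibliography}{99}
\setlength{\itemsep}{0pt}

\bibitem[Athey et~al.(2018)]{AIW} S. Athey, G. W. Imbens and S. Wager. Approximate residual balancing: De-biased inference of average treatment effects in high dimensions. \emph{J. R. Stat. Soc. B}, 80, 2018. arXiv:1604.07125.

\bibitem[Balakrishnan et~al.(2023)]{BKW} S. Balakrishnan, E. H. Kennedy and L. Wasserman. The fundamental limits of structure-agnostic functional estimation. arXiv:2305.04116, 2023.

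\bibitem[Berthet and Rigollet(2013)]{BR} Q. Berthet and P. Rigollet. Complexity theoretic lower bounds for sparse principal component detection. \emph{COLT}, 2013.

\bibitem[Bonvini et~al.(2024)]{BKDB} M. Bonvini, E. H. Kennedy, O. Dukes and S. Balakrishnan. Doubly-robust inference and optimality in structure-agnostic models with smoothness. arXiv:2405.08525, 2024.

\bibitem[Bradic et~al.(2019)]{BWZ} J. Bradic, S. Wager and Y. Zhu. Sparsity double robust inference of average treatment effects. arXiv:1905.00744, 2019.

\bibitem[Brakerski and D\"ottling(2020)]{BD} Z. Brakerski and N. D\"ottling. Hardness of LWE on general entropic distributions. \emph{EUROCRYPT}, 2020.

\bibitem[Bruna et~al.(2021)]{BRST} J. Bruna, O. Regev, M. J. Song and Y. Tang. Continuous LWE. \emph{STOC}, 2021.

\bibitem[Cai and Guo(2017)]{CG} T. T. Cai and Z. Guo. Confidence intervals for high-dimensional linear regression: Minimax rates and adaptivity. \emph{Ann. Statist.}, 45, 2017.

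\bibitem[Chernozhukov et~al.(2018)]{DML} V. Chernozhukov, D. Chetverikov, M. Demirer, E. Duflo, C. Hansen, W. Newey and J. Robins. Double/debiased machine learning for treatment and structural parameters. \emph{Econom. J.}, 21, 2018.

\bibitem[Diakonikolas et~al.(2017)]{DKS} I. Diakonikolas, D. M. Kane and A. Stewart. Statistical query lower bounds for robust estimation of high-dimensional Gaussians and Gaussian mixtures. \emph{FOCS}, 2017.

\bibitem[Diakonikolas et~al.(2023)]{DKR} I. Diakonikolas, D. M. Kane and L. Ren. Near-optimal cryptographic hardness of agnostically learning halfspaces and ReLU regression under Gaussian marginals. \emph{ICML}, 2023.

\bibitem[Dodis and Yu(2013)]{DY} Y. Dodis and Y. Yu. Overcoming weak expectations. \emph{TCC}, 2013.

\bibitem[Farrell(2015)]{Farrell} M. H. Farrell. Robust inference on average treatment effects with possibly more covariates than observations. \emph{J. Econometrics}, 189, 2015.

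\bibitem[Gu(2026)]{Gu} Y. Gu. Optimal use of a black-box learner in semiparametric estimation. arXiv:2607.21541, 2026.

\bibitem[Gu et~al.(2026)]{GYCF} Y. Gu, Q. Yin, T. Cai and J. Fan. Optimally taming biases in black-box models for efficient semiparametric estimation. arXiv:2606.06368, 2026.

\bibitem[Gupte et~al.(2022)]{GVV} A. Gupte, N. Vafa and V. Vaikuntanathan. Continuous LWE is as hard as LWE \& applications to learning Gaussian mixtures. \emph{FOCS}, 2022.

\bibitem[Hirshberg and Wager(2020)]{HW20} D. A. Hirshberg and S. Wager. Debiased inference of average partial effects in single-index models: Comment on Wooldridge and Zhu. \emph{J. Bus. Econom. Statist.}, 38, 2020.

\bibitem[Hirshberg and Wager(2021)]{HW21} D. A. Hirshberg and S. Wager. Augmented minimax linear estimation. \emph{Ann. Statist.}, 49, 2021.

\bibitem[Hu and Simchi-Levi(2026)]{HS} H. Hu and D. Simchi-Levi. Sharp structure-agnostic minimax risk for partial linear models. arXiv:2609.07997, 2026.

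\bibitem[Ibragimov et~al.(1987)]{INK} I. A. Ibragimov, A. S. Nemirovskii and R. Z. Khas'minskii. Some problems on nonparametric estimation in Gaussian white noise. \emph{Theory Probab. Appl.}, 31, 1987.

\bibitem[Jin and Syrgkanis(2024)]{JS} J. Jin and V. Syrgkanis. Structure-agnostic optimality of doubly robust learning for treatment effect estimation. arXiv:2402.14264, 2024.

\bibitem[Kim et~al.(2023)]{KLSS} D. Kim, D. Lee, J. Seo and Y. Song. Toward practical lattice-based proof of knowledge from Hint-MLWE. \emph{CRYPTO}, 2023.

\bibitem[Koltchinskii and Zhilova(2021)]{KZ} V. Koltchinskii and M. Zhilova. Efficient estimation of smooth functionals in Gaussian shift models. \emph{Ann. Inst. H. Poincar\'e Probab. Statist.}, 57, 2021.

\bibitem[Kong(2025)]{Kong} J. Kong. Causal inference in high-dimensional generalized linear models with binary outcomes. Preprint, 2025.

\bibitem[Ledoux and Talagrand(1991)]{LT} M. Ledoux and M. Talagrand. \emph{Probability in Banach Spaces}. Springer, 1991.

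\bibitem[Lepski et~al.(1999)]{LNS} O. Lepski, A. Nemirovski and V. Spokoiny. On estimation of the $L_r$ norm of a regression function. \emph{Probab. Theory Related Fields}, 113, 1999.

\bibitem[Liu et~al.(2023)]{LWW} L. Liu, X. Wang and Y. Wang. Root-$n$ consistent semiparametric learning with high-dimensional nuisance functions under minimal sparsity. arXiv:2305.04174, 2023.

\bibitem[Negahban et~al.(2012)]{NRWY} S. Negahban, P. Ravikumar, M. J. Wainwright and B. Yu. A unified framework for high-dimensional analysis of $M$-estimators with decomposable regularizers. \emph{Statist. Sci.}, 27, 2012.

\bibitem[Raskutti et~al.(2010)]{RWY} G. Raskutti, M. J. Wainwright and B. Yu. Restricted eigenvalue properties for correlated Gaussian designs. \emph{J. Mach. Learn. Res.}, 11, 2010.

\bibitem[Regev(2009)]{Regev} O. Regev. On lattices, learning with errors, random linear codes, and cryptography. \emph{J. ACM}, 56, 2009.

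\bibitem[Robins et~al.(1994)]{RRZ} J. M. Robins, A. Rotnitzky and L. P. Zhao. Estimation of regression coefficients when some regressors are not always observed. \emph{J. Amer. Statist. Assoc.}, 89, 1994.

\bibitem[Song et~al.(2021)]{SZB} M. J. Song, I. Zadik and J. Bruna. On the cryptographic hardness of learning single periodic neurons. \emph{NeurIPS}, 2021.

\bibitem[Tiegel(2023)]{Tiegel} S. Tiegel. Hardness of agnostically learning halfspaces from worst-case lattice problems. \emph{COLT}, 2023.

\bibitem[van der Laan et~al.(2024)]{LLC} L. van der Laan, A. Luedtke and M. Carone. Doubly robust inference via calibration. arXiv:2411.02771, 2024.

\bibitem[Xie and Huang(2026)]{XH} J. Xie and D. Huang. Linear functional testing with general loadings in sparse regression: Separation rates and computational barriers. arXiv:2605.21360, 2026.

\bibitem[Zhang et~al.(2014)]{ZWJ} Y. Zhang, M. J. Wainwright and M. I. Jordan. Lower bounds on the performance of polynomial-time algorithms for sparse linear regression. \emph{COLT}, 2014.

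\bibitem[Zubizarreta(2015)]{Zub} J. R. Zubizarreta. Stable weights that balance covariates for estimation with incomplete outcome data. \emph{J. Amer. Statist. Assoc.}, 110, 2015.

\end{thebibliography}}

\appendix

\section{Proofs}

Constants may depend on the fixed parameters of the model, but not on $n$. We write $\varphi$ for the standard normal density and $h_0,h_1,\dots$ for the orthonormal Hermite polynomials. For standard normals $u,u'$ that are jointly Gaussian with correlation $t$, we have $\E[h_j(u)h_l(u')]=t^j\,1\{j=l\}$.

In the lower bounds we specify only the law of $(X,W,Y)$. Drawing each $Y(w)$ from the conditional law of $Y$ given $X$ and $W=w$, independently of $W$ given $X$, extends it to an unconfounded model.

\subsection*{Proof of Proposition \ref{p:main}}

We have $Y-\hmuc(X)=W\tau(X)+\varepsilon+(\muc-\hmuc)(X)$ and $ZW=W$, which gives the decomposition. The first bound is H\"older's inequality. The second follows by taking $b=\beta$ in the definition of $I_{\rm ex}$. \qed

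\subsection*{Proof of Lemma \ref{l:pilot}}

The gradient of the loss at $\beta$ is $-\E_1[(1-W)\varepsilon X]$. Work on the event in Assumption \ref{a:design}, and condition on the covariates and treatments. Each coordinate of the gradient is sub-Gaussian with parameter at most $3\sigma^2\nu/n$. So its sup-norm is at most $\lambda/2$, except with probability $2/p$. On this event the objective is coercive, and a minimizer exists.

Let $v=\hb-\beta$ and let $T$ be the support of $\beta$. The first-order conditions give
\[
0\le M(v)\le\lambda(\|v_T\|_1-\|v_{T^c}\|_1)+\tfrac\lambda2\|v\|_1 .
\]
Hence $\|v\|_1\le4\|v_T\|_1\le4\sqrt k\|v\|_2$ and $M(v)\le\frac32\lambda\sqrt k\|v\|_2$. Because $\psi$ is monotone, $M(tv)/t$ is non-decreasing in $t>0$, so $M(v)\ge\omega\|v\|_2\min(1,\|v\|_2)$. Since $\lambda\sqrt k\to0$, both bounds follow. The last claim uses $|\hmuc(x)-\muc(x)|\le L|x\cdot v|$. \qed

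\subsection*{Proof of Theorem \ref{t:upper}}

Condition on the first half, and suppose that the bounds of Lemma \ref{l:pilot} hold. The weights $\gamma_i^*=e(X_i)/(1-e(X_i))$ are feasible. Given the covariates, the corresponding $Z_i^*$ are independent, centered and bounded by $1/\eta$. Any feasible weights have $|Z_i-Z_i^*|\le\delta/\eta^2$. Thus, for any function $f$ determined by the first half,
\begin{equation}
\label{eq:box}
|\E_2[Zf(X)]|\le|\E_2[Z^*f(X)]|+\frac{\delta}{\eta^2}\E_2|f(X)|=O_P\big(n^{-1/2}\|f\|_{L_2}+\delta\|f\|_{L_1}\big).
\end{equation}

\emph{Linearized balancing.} With $v=\hb-\beta$, we have $|R(x)|\le L\min(|x\cdot v|,|x\cdot v|^\alpha)$. So $\|R\|_{L_2}=O(\rho)$ and, by Jensen's inequality, $\|R\|_{L_1}=O(\rho^\alpha)$. By \eqref{eq:box}, $\E_2[ZR(X)]=O_P(\rho/\sqrt n+\delta\rho^\alpha)$. Hoeffding's inequality and a union bound give $I_{\rm lin}(\gamma)\le I_{\rm lin}(\gamma^*)=O_P(\sqrt{\log(p)/n})$. Proposition \ref{p:main} now yields $B=O_P(\rho^2+\delta\rho^\alpha+\rho/\sqrt n)$.

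\emph{Exact balancing.} Each map $t\mapsto\psi(X_i\cdot\hb+t)-\psi(X_i\cdot\hb)$ is $L$-Lipschitz and vanishes at zero. Let $\varsigma_i$ be independent random signs. Symmetrization and the contraction inequality \citep[Theorem 4.12]{LT} bound the expectation of $I_{\rm ex}(\gamma^*)$, given the covariates, by
\[
\frac{4L}{\eta}\cdot\frac{6\lambda k}{\omega}\cdot\E_\varsigma\big\|\E_2[\varsigma X]\big\|_\infty .
\]
This is $O(\rho^2)$ on the event in Assumption \ref{a:design}. Hence $|B|\le I_{\rm ex}(\gamma)\le I_{\rm ex}(\gamma^*)=O_P(\rho^2)$.

For both methods, \eqref{eq:box} with $f=\muc-\hmuc$ also gives $B=O_P(\delta\rho+\rho/\sqrt n)$. Taking the smaller of the two bounds shows that $B=O_P(b_n)+o_P(n^{-1/2})$.

The weights do not use the outcomes in the second half. Given the first half and all covariates and treatments, the variables $Z_i\varepsilon_i$ are therefore independent and centered, with bounded fourth moments. Since $Z_i=1$ on the treated and $\nt$ is of order $n$, the variance $V$ is of order $1/n$. Lyapunov's theorem gives the normal limit. As $\bar\tau-\tau=O_P(n^{-1/2})$, the rate follows as well. Finally, the residual in $\hat V$ equals $\varepsilon_i+W_i(\tau(X_i)-\tau)$ plus a term with mean square $o_P(1)$. The conditional law of large numbers then gives $\hat V=V+\nt^{-2}\sum_iW_i(\tau(X_i)-\tau)^2+o_P(1/n)$. \qed

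\bigskip

The next lemma shows that the designs used in the lower bounds belong to the model.

\begin{lemm}
\label{l:design}
Suppose that $\psi'\ge c_\psi>0$, $e\le3/4$ and $k=\lfloor n^\kappa\rfloor$. Let $X$ be either an intercept and $p-1$ independent standard normals, or a stratified design with $J(q+1)\le k$. Then Assumption \ref{a:design} holds for large $n$, with $\nu$ and $\omega/c_\psi$ absolute constants.
\end{lemm}

\begin{proof}
In both cases $\E[XX^\top]=I$, and the bound on $\E_h[X_j^2]$ follows from binomial and chi-square tail bounds. Next, $M(v)\ge c_\psi\E_1[(1-W)(X\cdot v)^2]$. Because $1-e\ge1/4$, the treatments can be generated so that the controls contain a subsample that includes each unit with probability $1/4$, independently of the covariates. It suffices to bound the quadratic form on this subsample. Each event below fails with probability $o(1/n)$.

In the first case, the subsample has size $N\ge n/16$. Let $\bG$ be its matrix of Gaussian covariates, and write $v=(v_0,v')$. Theorem 1 of \citet{RWY} gives $\|\bG v'\|_2/\sqrt N\ge\|v'\|_2/4-9\sqrt{\log(p)/N}\,\|v'\|_1$ for all $v'$. The column means of $\bG$ are all $O(\sqrt{\log(n)/n})$. When $\|v\|_1\le4\sqrt k\|v\|_2$, the cross term with the intercept is thus $o(\|v\|_2^2)$, and $\|v_0\mathbf 1+\bG v'\|_2^2/N\ge(1/16-o(1))\|v\|_2^2$.

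In the second case, each stratum contributes at least $n/(16J)\ge(q+1)n^{1-\kappa}/16$ units to the subsample. By the standard bound on the extreme singular values of a Gaussian matrix and a chi-square bound on its column means, the empirical second-moment matrix of $(1,G)$ over these units is at least $I/2$, in every stratum. Summing over strata gives the claim for all $v$.
\end{proof}

\subsection*{Proof of Theorem \ref{t:gauss}}

Write $r_n=n^{-\upsilon}\delta(k/n)^{\alpha/2}$. Suppose, to the contrary, that some polynomial-time estimator has $\sup\PP[|\htau-\tau|\ge r_n]\le1/2-c$ for all large $n$, where $c>0$. Fix an integer $m>\max(1/\kappa,1/\upsilon)$. Given the dimension $d$, set
\[
n=d^m,\qquad A=m+1,\qquad q=k-1,\qquad\Gamma=36\sqrt{nd/q},\qquad a=\Gamma^{-\alpha}/2,
\]
and let $\psi(t)=t+a\sin(\Gamma t)$. For large $d$ we have $d<q\le n$. Moreover $1/2\le\psi'\le3/2$ and
\[
|\psi'(t)-\psi'(t')|\le a\Gamma\min(2,\Gamma|t-t'|)\le2a\Gamma^\alpha|t-t'|^{\alpha-1}=|t-t'|^{\alpha-1},
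\]
so the link is admissible. We transform $n$ pairs $(G_i,\Theta_i)$ into a study in three steps.

\medskip\noindent\emph{Step 1: a Gaussian secret.} Draw $D=(72d/q)\,\chi^2_q$, and abort if $D<36d$. This has probability $o(1)$. Draw $G_i'\sim\nn(0,I_{q-d})$ and a uniformly random $q\times q$ orthogonal matrix $O$. Define
\[
\tilde G_i=O(G_i,G_i'),\qquad\tilde\Theta_i=\Theta_i+\sqrt{D-36d}\;G'_{i1}.
\]
All phases are taken modulo $2\pi$. In the planted case, $\tilde\Theta_i=\tilde G_i\cdot z+d^{-A}\xi_i$, where
\[
z=O\big(6\sqrt d\,w,\ \sqrt{D-36d},\ 0,\dots,0\big).
\]
Given $(w,D,O)$, the $\tilde G_i$ are independent standard normal vectors, so they are independent of $z$. The law of $z$ is rotation invariant, and $\|z\|_2^2=D$. Up to an error $o(1)$ in total variation, we may therefore take $z\sim\nn(0,(72d/q)I)$. Equivalently, $z/\Gamma\sim\nn(0,I/(18n))$.

\medskip\noindent\emph{Step 2: linear outcomes.} Let $\bG$ be the matrix with rows $\tilde G_i$, and abort if $\|\bG\|_{\rm op}^2>9n$. This also has probability $o(1)$. Fix any known center $b^0\in\RR^q$, and consider the Bayesian linear model
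\begin{equation}
\label{eq:bayes}
b\sim\nn(b^0,I/(9n)),\qquad Y^\circ\mid b,\bG\sim\nn(\bG b,I_n),
\end{equation}
with $b$ independent of $\bG$. The posterior of $b$ is $\nn(\bar b,\Sigma)$, where
\[
\Sigma=(9nI+\bG^\top\bG)^{-1}\succeq I/(18n),\qquad\bar b=b^0+\Sigma\bG^\top(Y^\circ-\bG b^0).
\]
Draw $Y^\circ$ from its marginal law given $\bG$. Then draw $b'\sim\nn(\bar b,\Sigma-I/(18n))$, and put $\Phi_i=\tilde\Theta_i+\Gamma\,\tilde G_i\cdot b'$.

In the planted case, define $b=b'+z/\Gamma$; the algorithm does not know this vector. Since $z$ is independent of $(\bG,Y^\circ,b')$, the law of $b$ given $(\bG,Y^\circ)$ is $\nn(\bar b,\Sigma)$. Hence, given $\bG$, the pair $(b,Y^\circ)$ follows \eqref{eq:bayes}, and
\[
\Phi_i=\Gamma\,\tilde G_i\cdot b+d^{-A}\xi_i,
\]
with $\xi$ independent of $(\bG,b,Y^\circ)$. In the uniform case, the $\Phi_i$ are independent, uniform, and independent of $(\bG,Y^\circ)$.

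\medskip\noindent\emph{Step 3: two studies.} Let $X_i$ consist of an intercept, $\tilde G_i$, and $p-k$ new standard normals. Draw independent uniform phases $U_i$ and one fair bit $H$. Set
\[
(\theta_i,\theta_i')=\begin{cases}(\Phi_i,\ U_i)&\text{if }H=0,\\(U_i,\ \Phi_i-\Gamma a\delta/2)&\text{if }H=1,\end{cases}
\]
and generate
\[
W_i\sim\text{Bernoulli}\Big(\frac{1+\delta\sin\theta_i}{2}\Big),\qquad Y_i=Y_i^\circ+a\sin\theta_i+a\sin\theta_i' .
\]
Run the estimator on $(X_i,W_i,Y_i)_{i\le n}$, and accept if $1\{\htau>a\delta/2\}=H$. After an abort, accept with probability $1/2$. The whole algorithm runs in time polynomial in $d$.

\medskip\noindent\emph{Analysis.} In the uniform case, all the $\theta_i$ and $\theta_i'$ are independent and uniform given the covariates and $Y^\circ$, for either value of $H$. The study is then independent of $H$, and the algorithm accepts with probability $1/2$.

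In the planted case we may set $\xi=0$. Indeed, given $(\bG,b,U,H,\xi)$, the $W_i$ and $Y_i$ are independent Bernoulli and unit-variance normal variables, whose means move by at most $d^{-A}|\xi_i|$. The cost in total variation is $O(nd^{-A})=o(1)$. Up to the abort events, the units are now independent and identically distributed given $(b,H)$.

If $H=0$, then $e(X)=(1+\delta\sin(\Gamma\tilde G\cdot b))/2$, and $Y$ equals $\psi(\tilde G\cdot b)$ plus centered noise that is independent of $(X,W)$. So $\tau=0$. If $H=1$, then $W$ is a fair coin independent of $X$, and $\E[\sin U\mid W]=\delta(W-1/2)$. Therefore
\[
\E[Y\mid X,W]=\tilde G\cdot b+a\sin\big(\Gamma(\tilde G\cdot b-a\delta/2)\big)+a\delta(W-1/2)=\psi(\tilde G\cdot b-a\delta/2)+a\delta W,
\]
and the effect is constant and equal to $a\delta$. In both cases the noise is a standard normal plus an independent bounded variable. By Lemma \ref{l:design}, both laws belong to $\mathcal P_n(\alpha)$ for every $b$.

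Finally, $a\delta$ is at least a constant times $n^{-1/m}\delta(k/n)^{\alpha/2}$, which exceeds $2r_n$ for large $n$. The algorithm thus accepts with probability at least $1/2+c-o(1)$ in the planted case. This contradicts Assumption \ref{a:lattice}. \qed

\subsection*{Proof of Theorem \ref{t:kink}}

The last sentence of the theorem is Lemma \ref{l:design}. For the lower bound, choose an integer $m_1>\max(1/\kappa,2/\upsilon)$ and let $K=4m_1$. For an integer $m_2$ and a dimension $d$, set
\[
q=d^{m_2},\qquad n=q^{m_1},\qquad J=\Big\lfloor\frac{k}{q+1}\Big\rfloor,\qquad a=\sqrt{J/n},\qquad\Gamma=6\sqrt d .
\]
It suffices to consider sample sizes of this form. Since $a\le n^{-(1-\kappa)/2}$, we can fix $m_2$ so large that
\begin{equation}
\label{eq:params}
\Gamma^{K+3}=o(n^{\upsilon/2})\qquad\text{and}\qquad a^{2-\alpha}\,\Gamma^{K+3}\to0 .
\end{equation}
Let $u$ denote a standard normal variable, and define
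\[
f(u)=\psi(au)/a,\qquad\chi(u)=1\{|u|\le\log n\}.
\]
As $\psi$ is Lipschitz, the remainder in \eqref{eq:sing} is $O(t^2)$ on the whole line. Thus
\begin{equation}
\label{eq:f}
f(u)=c_1u+c_2a^{\alpha-1}u_+^\alpha+O(au^2).
\end{equation}
We call a quantity negligible if it is smaller than every power of $1/n$. The first task is to construct the propensity score.

\begin{lemm}
\label{l:match}
For a small enough constant $c_0>0$, put $\epsilon=c_0\,\delta\,a^{\alpha-1}\Gamma^{-K-3}$. For large $d$, there is a function
\[
g(u)=\sum_{l=1}^{K+1}\{x_l\cos(l\Gamma u)+y_l\sin(l\Gamma u)\},\qquad\sum_l(|x_l|+|y_l|)\le1,
\]
such that, for $j=0,\dots,K$,
\begin{equation}
\label{eq:match}
\E[(1+\delta g(u))f(u)\chi(u)h_j(u)]=\E[f(u+\epsilon)\chi(u)h_j(u)].
\end{equation}
\end{lemm}

\begin{proof}
Let $\mathbf M$ be the linear map from the coefficients $(x,y)$ to $(\E[gf\chi h_j])_{j\le K}$. Since $f$ is $L$-Lipschitz, \eqref{eq:match} asks for $\mathbf M(x,y)$ to equal a given vector of norm $O(\epsilon/\delta)$. It is enough to show that the smallest singular value of $\mathbf M^\top$ is at least a constant times $a^{\alpha-1}\Gamma^{-K-3}$. That is, for every real polynomial $P$ of degree at most $K$ with $\E[P(u)^2]=1$, we need
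\begin{equ}\end{equ}
\begin{equation}
\label{eq:sv}
\max_{1\le l\le K+1}\big|\E[e^{il\Gamma u}f(u)\chi(u)P(u)]\big|\ge c\,a^{\alpha-1}\Gamma^{-K-3}.
\end{equation}
All bounds below are uniform in $P$. Let $\zeta=l\Gamma$. The truncation $\chi$ has a negligible effect. So does the linear term in \eqref{eq:f}, because the Fourier transform of $uP\varphi$ has Gaussian decay. Hence
\[
\E[e^{i\zeta u}f\chi P]=c_2a^{\alpha-1}F(\zeta)+O(a),\qquad F(\zeta)=\int_0^\infty u^\alpha P(u)\varphi(u)e^{i\zeta u}\,du .
\]
Let $P_0,\dots,P_K$ be the first Taylor coefficients of $P(u)\varphi(u)e^u$ at zero. They are an invertible linear function of $P$, so $\max_r|P_r|$ is bounded below. The function
\[
u^\alpha\Big\{P(u)\varphi(u)-e^{-u}\sum_{r\le K}P_ru^r\Big\}
\]
is $u^{\alpha+K+1}$ times a smooth function whose derivatives all decay exponentially. On $[0,\infty)$, its derivatives up to order $K+1$ vanish at zero, that of order $K+2$ is bounded, and that of order $K+3$ is integrable. Integrating by parts $K+3$ times gives
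\[
F(\zeta)=\sum_{r=0}^KC_rP_r(1-i\zeta)^{-\alpha-r-1}+O(\zeta^{-K-3}),\qquad C_r=\int_0^\infty u^{\alpha+r}e^{-u}\,du>0 .
\]
Now $(1-il\Gamma)^{-1}=z_l/\Gamma$, where $z_l\to i/l$ as $d\to\infty$. The square matrix $(z_l^{\alpha+1+r})_{l,r}$ thus converges to a row-scaled Vandermonde matrix, which is invertible. It follows that
\[
\max_l|F(l\Gamma)|\ge c\max_r|P_r|\,\Gamma^{-\alpha-r-1}-O(\Gamma^{-K-3})\ge c'\,\Gamma^{-\alpha-K-1}\ge c'\,\Gamma^{-K-3},
\]
where we used $\alpha<2$. By \eqref{eq:params}, the $O(a)$ error is of smaller order than $a^{\alpha-1}\Gamma^{-K-3}$. This proves \eqref{eq:sv}.
\end{proof}

The coefficients of $g$ solve a linear system of fixed size, with inverse-polynomial singular values and entries given by one-dimensional integrals. They can be computed to any inverse-polynomial accuracy in polynomial time.

\medskip\noindent\emph{Step 1: two hypotheses.} Give the strata independent uniformly random unit vectors $s_1,\dots,s_J\in\RR^q$. For a unit in stratum $j$, let $u=G\cdot s_j$. Define
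\begin{align*}
H_0:&\qquad e=(1-\delta g(u))/2,&\muc&=\mu_0(u):=\psi(au),\\
H_1:&\qquad e=1/2,&\muc&=\mu_1(u):=\psi(a(u+\epsilon)).
\end{align*}
Under both hypotheses, treated outcomes are fair random signs. Under $H_h$, a control outcome is a random sign with mean $\mu_h\chi$, plus $\mu_h(1-\chi)$. This is well defined for large $n$, since $|\mu_h\chi|=O(a\log n)\to0$. For every choice of the $s_j$, Assumptions \ref{a:unconf}--\ref{a:overlap} hold.

The effects $\tau_0$ and $\tau_1$ under the two hypotheses do not depend on the $s_j$. We have $\tau_1=-\E[\mu_1]$ and $\tau_0=-\E[(1-\delta g)\mu_0]/\E[1-\delta g]$. Here $|\E[g]|\le e^{-\Gamma^2/2}$ is negligible. By \eqref{eq:match} with $j=0$, $\E[\delta g\mu_0]=\E[\mu_1-\mu_0]$ up to a negligible error. Up to such an error, then,
\[
\tau_0-\tau_1=2\,\E[\mu_1-\mu_0]=2a\int_0^\epsilon\E[uf(u+t)]\,dt,
\]
where the last step is Stein's identity. By \eqref{eq:f}, the integrand converges uniformly to $c_1+\frac12c_2\,1\{\alpha=1\}$. This limit is positive. For $\alpha>1$ that is assumed, and for $\alpha=1$ it is the mean of two distinct non-negative slopes. Therefore
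\begin{equation}
\label{eq:gap}
\tau_0-\tau_1\asymp\delta a^\alpha\Gamma^{-K-3}\gtrsim\delta(k/n)^{\alpha/2}q^{-1}\Gamma^{-K-3}\gg n^{-\upsilon}\delta(k/n)^{\alpha/2}.
\end{equation}
If \eqref{eq:lower} failed, comparing $\htau$ with $(\tau_0+\tau_1)/2$ would give a polynomial-time test $T\in\{0,1\}$ with $\E_{H_0}[T]-\E_{H_1}[T]\ge c>0$ for all large $d$. We show that no such test exists.

With probability $1-o(1)$, every unit has $\chi=1$ and every stratum has at most $2n/J$ units. We may therefore drop the term $\mu_h(1-\chi)$ from the outcomes, and condition the stratum labels on the second event. Let $Q$ be the law under which $G$ is standard normal, $W$ is a fair coin and $Y$ is a fair sign, all independent. Put $\bar\mu_0=(1+\delta g)\mu_0\chi$ and $\bar\mu_1=\mu_1\chi$. Given its stratum's direction, a unit has the following density with respect to $Q$:
\begin{align*}
H_0:&\qquad1+(1-2W)\,\delta g(u)+(1-W)Y\bar\mu_0(u),\\
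H_*:&\qquad1+(1-W)Y\bar\mu_0(u),\\
H_1:&\qquad1+(1-W)Y\bar\mu_1(u).
\end{align*}
The middle line defines an auxiliary hypothesis. Note that $\E[\bar\mu_h^2]=O(a^2)=O(J/n)$.

\medskip\noindent\emph{Step 2: $H_*$ and $H_1$ are statistically close.} Consider a stratum with $N\le2n/J$ units and direction $s$. Let $\Lambda_s$ be the difference between its likelihood ratios under $H_*$ and $H_1$. Expand $\Lambda_s$ in products of Hermite polynomials of $G_1\cdot s,\dots,G_N\cdot s$, and let $F_j\ge0$ be the squared $L_2(Q)$ norm of the part of total degree $j$. Then
\[
\E_Q[\Lambda_s\Lambda_{s'}]=\sum_{j\ge0}F_j\,(s\cdot s')^j .
\]
The part of total degree $j$ involves only the Hermite coefficients of $\bar\mu_0$ and $\bar\mu_1$ of order at most $j$. By \eqref{eq:match} these agree up to order $K$, so $F_j=0$ for $j\le K$. Also,
\[
\sum_jF_j=\E_Q[\Lambda_s^2]\le\sum_{h=0,1}\big(1+\tfrac12\E[\bar\mu_h^2]\big)^N=O(1).
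\]
For independent uniform $s$ and $s'$, it follows that
\[
\big\|\E_s\Lambda_s\big\|^2_{L_2(Q)}\le C\,\E|s\cdot s'|^{K+1}=O(q^{-(K+1)/2})=O(n^{-2}).
\]
The strata are independent given the labels. So the total variation distance between $H_*$ and $H_1$ is $O(J/n)=o(1)$, and $\E_{H_0}[T]-\E_{H_*}[T]\ge c/2$ for large $d$.

\medskip\noindent\emph{Step 3: $H_0$ and $H_*$ are computationally close.} Define two laws for a single unit, with densities
\[
\mathsf A_s:\ 1+2(1-2W)\,\delta g(G\cdot s),\qquad\mathsf B_s:\ 1+2(1-W)Y\bar\mu_0(G\cdot s)
\]
with respect to $Q$. They are non-negative because $\delta\le1/2$, $|g|\le1$ and $\bar\mu_0\to0$ uniformly. A unit has law $(\mathsf A_s+\mathsf B_s)/2$ under $H_0$, and law $(Q+\mathsf B_s)/2$ under $H_*$.

Draw the stratum labels and a uniformly random index $j\le J$. Generate the strata before $j$ from $H_0$ and those after $j$ from $H_*$, using fresh directions. Mark each unit in stratum $j$ as type A or type B by a fair coin, and fill in the type B units with draws from $Q$. Call all of this $\mathcal R$. It can be sampled in polynomial time.

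Let $s$ be a uniform unit vector independent of $\mathcal R$. Let $\ell(s,\mathcal R)$ be the likelihood ratio of the type B units under $\mathsf B_s$ against $Q$. Let $\Delta(s,\mathcal R)$ be the acceptance probability of $T$ when the type A units are drawn from $\mathsf A_s$, minus that when they are drawn from $Q$. Telescoping over $j$, and changing measure for the type B units, gives
\[
\E_{H_0}[T]-\E_{H_*}[T]=J\,\E[\ell(s,\mathcal R)\,\Delta(s,\mathcal R)].
\]
Moreover $\E[\ell^2]\le(1+2\E[\bar\mu_0^2])^{2n/J}=O(1)$. By the Cauchy--Schwarz inequality,
\begin{equation}
\label{eq:square}
\E[\Delta^2]\ge c'/J^2\ge c'/n^2 .
\end{equation}

We convert \eqref{eq:square} into an algorithm for \eqref{eq:clwe}, with $A=3m_1m_2+1$. Pad each $G_i$ with $q-d$ independent standard normals, and apply one uniformly random rotation to all the resulting vectors. In the planted case, the phases become $\Gamma\,G_i\cdot s+d^{-A}\xi_i$ for a uniform $s\in\RR^q$. Write $g(u)=\tilde g(\Gamma u)$, where $\tilde g$ is $2\pi$-periodic and $(K+1)$-Lipschitz with mean zero. From each pair, create a unit by setting $W_i=0$ with probability $1/2+\delta\tilde g(\Theta_i)$ and letting $Y_i$ be a fair sign. In the uniform case this unit has law $Q$. In the planted case its law is within $O(d^{-A})$ of $\mathsf A_s$ in total variation.

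Now draw $\mathcal R$ once, and complete the study in four conditionally independent ways. Two completions use disjoint batches of the created units as the type A units, and two use new draws from $Q$. Let $T_1,T_2$ and $T_1',T_2'$ be the corresponding outputs of the test, each run with fresh randomness. Accept with probability $(1+\Pi)/2$, where
\[
\Pi=(T_1-T_1')(T_2-T_2').
\]
In the uniform case, $\E[\Pi]=0$. In the planted case, the two factors are independent given $(s,\mathcal R)$, so
\[
\E[\Pi]=\E[\Delta^2]+O(nd^{-A})\ge c'/n^2-o(n^{-2}).
\]
This polynomial-time algorithm has inverse-polynomial advantage for all large $d$, which contradicts Assumption \ref{a:lattice}. \qed

\subsection*{Proof of Proposition \ref{p:stat}}

Take the identity link and the Gaussian design of Lemma \ref{l:design}. Shifting the treated outcomes by a small multiple of $n^{-1/2}$ gives the first term of $r_n^{\rm stat}$, by the usual two-point argument.

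For the second term, let $q=k-1$, let $T$ be a uniformly random $q$-subset of the Gaussian coordinates, and put $u=q^{-1/2}\sum_{j\in T}X_j$. Set $r=c_0\rho$ and $t=c_0\min(\rho,\delta)$ for a small constant $c_0$. Under $P_T$, let $e(X)=(1+t\operatorname{sign}u)/2$, let control outcomes be $\nn(ru,1)$, and let treated outcomes be $\nn(0,1)$. Let $Q$ have the same marginal laws for $X$ and for $(W,Y)$, but make them independent. All these laws belong to the model; under $Q$, only the intercept is nonzero. The effect is $-rt\sqrt{2/\pi}$ under $P_T$ and $+rt\sqrt{2/\pi}$ under $Q$.

Let $\pi(w,y\mid u)$ and $\pi(w,y)$ be the conditional and marginal densities of $(W,Y)$, and let $\pi_0(w,y)=\varphi(y)/2$. Jensen's inequality gives $\pi(w,y)\ge(1-t)e^{-r^2/2}\pi_0(w,y)\ge\pi_0(w,y)/2$. For a single observation, therefore,
\[
\chi^2(P_T\|Q)=\sum_w\int\frac{\Var_u[\pi(w,y\mid u)]}{\pi(w,y)}\,dy\le2\big\{(1+t^2)\E[e^{r^2u^2}]-1\big\}\le Cc_0^2\rho^2 .
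\]
Expanding in Hermite polynomials of $u$, the inner product under $Q$ of the likelihood ratios for $T$ and $T'$ is at most $1+\chi^2(P_T\|Q)\,|T\cap T'|/q$. A hypergeometric moment generating function is at most the corresponding binomial one. Hence the likelihood ratio of the $n$-sample mixture over $T$ has second moment at most
\[
\E\exp\big(Cc_0^2\,n\rho^2\,|T\cap T'|/q\big)\le\exp\big(q^2p^{2Cc_0^2}/(p-1)\big).
\]
Since $\kappa'>2\kappa$, this tends to one when $c_0$ is small. The mixture and $Q^n$ then merge in total variation, while their effects differ by a constant times $\rho\min(\rho,\delta)$. \qed

\subsection*{Proof of Corollary \ref{c:rates}}

Both upper bounds are given by Theorem \ref{t:upper}, and linearized balancing solves only convex programs of polynomial size. Proposition \ref{p:stat} gives the statistical lower bound. Each term of $r_n^{\rm poly}$ is, up to constants, a power of $n$ times a power of $\log n$, so $r_n^{\rm poly}$ has the order of either $r_n^{\rm stat}$ or $\delta\rho^\alpha$. In the first case, apply Proposition \ref{p:stat}. In the second, apply Theorem \ref{t:gauss} with $\upsilon/2$ in place of $\upsilon$. \qed

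\end{document}
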